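# Detours Come in Linearly Many Lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set of lengths of the paths between two vertices $s$ and $t$ of an undirected graph. Bezáková, Curticapean, Dell, and Fomin showed that if these paths cover a subgraph of large treewidth $w$, then two of their lengths differ by $\Omega(w)$. We prove that there are in fact $\Omega(w)$ distinct lengths, even under arbitrary positive edge weights.

We also prove that a path on which $m$ vertices are incident with chords can be rerouted to $\Omega(m)$ distinct lengths. Hence every $n$-vertex Hamiltonian graph of minimum degree at least three has $\Omega(n)$ distinct cycle lengths. This proves a conjecture of Jacobson and Lehel from 1999 and its strengthening by Verstraëte.

Finally, we reduce Longest Detour in polynomial time to Long Cycle with only a linear increase of the parameter $k$. A recent algorithm for Long Cycle then solves undirected Longest Detour in time $2^{o(k)}\cdot n^{O(1)}$.

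## 1 Introduction

Deciding whether a graph has a path of length $k$ is a basic problem of parameterized complexity. Color coding [2] solves it in time $2^{O(k)}n^{O(1)}$, and narrow sieves [4] take randomized time $1.657^kn^{O(1)}$ on undirected graphs. Bezáková, Curticapean, Dell, and Fomin [3] proposed to measure only the excess of a path over the distance $d_G(s,t)$ between its ends. They introduced two problems, both with input $(G,s,t,k)$ and parameter $k$.

> **Longest Detour.** Does some $(s,t)$-path have length at least $d_G(s,t)+k$?

> **Exact Detour.** Does some $(s,t)$-path have length exactly $d_G(s,t)+k$?

They solved both in single-exponential time on undirected graphs. The bases were later lowered [8, 1], for Longest Detour to $3.432$ with randomization. The structural heart of [3] concerns the graph $G_{s,t}$ induced by all vertices on $(s,t)$-paths: if its treewidth exceeds a fixed linear function of $k$, then a detour of excess at least $k$ exists.

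That theorem provides two path lengths that are far apart. It leaves open how many lengths there are, that is, for how many values of $k$ an exact detour exists.

Counting lengths has been difficult even when a spanning path is given. In 1999, Jacobson and Lehel conjectured that regular Hamiltonian graphs of degree at least three have $\Omega(n)$ distinct cycle lengths (see [6, 12]). Verstraëte [16] conjectured the same for all Hamiltonian graphs of minimum degree at least three. A bound of $\Omega(\sqrt n)$ follows from work of Milans, Pfender, Rautenbach, Regen, and West [12]. The best bound known to us is $n^{1-o(1)}$, due to Bucić, Gishboliner, and Sudakov [6].

### Our results

All graphs in this paper are undirected.

- **Treewidth forces linearly many exact detours.** For every assignment of positive edge weights, the $(s,t)$-paths have $\Omega(\operatorname{tw}(G_{s,t}))$ distinct lengths (Theorem 5). The same holds for the cycles of any graph of large treewidth. Complete graphs show that the order of growth is optimal. For example, $\alpha$-vertex-expanders with $\alpha\le1$ have treewidth $\Omega(\alpha n)$, so large ones have $\Omega(\alpha n)$ cycle lengths. Friedman and Krivelevich [9] proved a linear bound for expanders with a weaker dependence on $\alpha$.

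- **Chords force linearly many exact detours.** If $m$ vertices of an unweighted $(s,t)$-path are incident with chords, then the $(s,t)$-paths have $\Omega(m)$ distinct lengths (Theorem 6). The conjectures of Jacobson–Lehel and of Verstraëte follow (Corollary 7).

- **Long detours are no harder than long cycles.** Longest Detour is solvable in polynomial time with an oracle for cycles of length at least $\ell$, where $\ell\le120k$ (Theorem 15). The single-exponential bound of [3] was optimal under the exponential-time hypothesis. Following the reported refutation of that hypothesis, E S, Lokshtanov, Saurabh, and Xue [7] gave a subexponential algorithm for Long Cycle. Our reduction transfers it to Longest Detour (Corollary 16).

### Techniques

If two parts of a path can be rerouted independently, with sets of lengths $A$ and $B$, then all lengths in $A+B$ occur. Combining independent reroutings is also central to [6]. The obstacle is that $A+B$ may be hardly larger than $A$, while each split into independent parts wastes a constant fraction of the graph.

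We overcome this with the Plünnecke–Ruzsa inequality. It says that $A+B$ is much larger than $A$ whenever short signed sums of elements of $B$ take many more than $|A|$ values. Signed sums of path lengths are easier to control than the lengths themselves. For instance, two crossing chords give four paths whose signed sum isolates a single subpath; identities of this kind appear in [5] and in the rerouting argument of [3]. The gain from the inequality then pays for the waste in each split.

For the algorithm, we use the oracle to replace the pieces behind 2-separations by weighted edges, following Jansen [10]. The new ingredient is a win/win statement for the 3-connected pieces. After a simple normalization of the weights, either two paths between the terminals differ in length by at least $k$, or the terminals are at distance $O(k)$.

Section 2 collects notation and cited results. Section 3 proves the lower bounds, and Section 4 gives the algorithm.

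## 2 Preliminaries

Graphs are finite and simple. A *weighted* graph has positive real edge weights, and the *length* $w(P)$ of a path or cycle is its total weight. In an unweighted graph all weights are $1$. A *chord* of a path is an edge joining two non-consecutive vertices of the path.

The terminals $s,t$ are always distinct and in the same component. The *spectrum* $D(G,s,t)$ is the set of lengths of $(s,t)$-paths. The graph $G_{s,t}$ is computable in linear time [3], and $G_{s,t}+st$ is 2-connected or a single edge.

We use Menger's theorem in the following form. In a 2-connected graph, any two vertex sets of size at least two are joined by two disjoint paths that meet the sets only in their ends.

**Sumsets.** For finite nonempty $A,B\subseteq\mathbb R$, let $A\pm B=\{a\pm b: a\in A,\ b\in B\}$, and let $pB$ be the sum of $p$ copies of $B$. Define
$$\|B\|=|4B-2B|.$$
This quantity is monotone under inclusion and invariant under translation. It is at least each of $|B|$, $|B+B|$, and $|B-B|$. The elementary bound $|A+B|\ge|A|+|B|-1$ gives
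$$\|A+B\|\ge\|A\|+\|B\|-1.\tag{1}$$

**Proposition 1** (Plünnecke–Ruzsa [14, 13]). *If $|A+B|\le K|A|$, then $|pB-qB|\le K^{p+q}|A|$ for all positive integers $p,q$.*

Taking $p=4$ and $q=2$, we obtain
$$|A+B|\ge |A|^{5/6}\,\|B\|^{1/6}.\tag{2}$$

**Graph structure.** We need two known theorems.

**Proposition 2** (Leaf and Seymour [11]; see also [3]). *Let $F$ be a forest on $f\ge1$ vertices, and let $\operatorname{tw}(G)\ge\frac32f-1$. Then $G$ has a separation $(V_1,V_2)$ of order $f$ with the following properties.*

1. *$G[V_1]$ contains a minor model of $F$ in which each branch set has exactly one vertex of $V_1\cap V_2$.*
2. *Any two sets $S,T\subseteq V_1\cap V_2$ of equal size are joined in $G[V_2]$ by $|S|$ disjoint paths with no inner vertex in $V_1\cap V_2$.*

**Proposition 3** (Tutte [15]). *Each edge of a 3-connected graph lies on two induced cycles that share only this edge and its ends, and such that deleting the vertices of either cycle leaves a connected graph.*

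**Long cycles.** The problem Long Cycle asks whether an unweighted graph has a cycle of length at least $\ell$.

**Proposition 4** ([7, Theorem 1.2]). *Assuming the tensor contraction bound [7, Lemma 3.4], Long Cycle has a bounded-error randomized algorithm with running time $2^{O(\ell\log\log\ell/(\log\ell)^{1/4})}n^{O(1)}$.*

That contraction bound is taken in [7] from a recent manuscript of OpenAI. Only Corollary 16 depends on Proposition 4.

## 3 Linear lower bounds for exact detours

This section proves the following two theorems.

**Theorem 5.** *There is an absolute constant $c>0$ such that every weighted graph $G$ satisfies $|D(G,s,t)|\ge c\cdot\operatorname{tw}(G_{s,t})$.*

**Theorem 6.** *There is an absolute constant $c>0$ with the following property. If $P$ is an $(s,t)$-path in an unweighted graph $G$, and $m$ vertices of $P$ are incident with chords of $P$, then $|D(G,s,t)|\ge cm$.*

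The statements about cycles follow directly.

**Corollary 7.** *Every $n$-vertex Hamiltonian graph of minimum degree at least three has at least $cn$ distinct cycle lengths. Every weighted graph $G$ has at least $c\cdot\operatorname{tw}(G)-1$ distinct cycle lengths.*

*Proof.* Let $st$ be an edge of a Hamilton cycle. The rest of the cycle is a path in $G-st$ on which every vertex is incident with a chord. Apply Theorem 6 in $G-st$, and close each path with the edge $st$.

For the second statement, we may assume that $G$ has an edge. Choose an edge $st$ in a block of maximum treewidth. This block is $G_{s,t}$ and has the same treewidth as $G$. Apply Theorem 5, and note that every $(s,t)$-path other than $st$ closes to a cycle. ∎

### 3.1 Overview of the proofs of Theorems 5 and 6

Both proofs rest on one configuration.

**Definition 8.** A *comb* consists of two disjoint weighted paths $X$ and $Y$, together with $m$ internally disjoint paths, called *rungs*. Each rung joins $X$ to $Y$ and has no inner vertex on $X\cup Y$.

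Rung $i$ has length $h_i$. Its ends have positions $x_i$ and $y_i$, measured by length along $X$ and $Y$. The comb is *proper* if the $x_i$ are not all equal and one of the following holds:

- (i) the $x_i$ are distinct and the $y_i$ are distinct;
- (ii) all $h_i$ are equal, and the $x_i$ are distinct or the $y_i$ are distinct.

The *spectrum* of the comb is the set of lengths of its paths between the two ends of $X$.

**Lemma 9.** *There is an absolute constant $\gamma>0$ such that the spectrum of every proper comb with $m$ rungs has at least $\gamma m$ elements.*

We prove this lemma in §3.2 and deduce the theorems in §3.3 and §3.4. Two general tools are each used twice. The first is the induction described in the introduction.

**Lemma 10.** *Consider a family of instances, each with a positive integer size and a finite nonempty spectrum in $\mathbb R$. Let $0<a<1$ and $m_0\ge1$. Suppose that for every instance of size $m\ge m_0$, its spectrum $D$ satisfies one of the following:*

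- *(a) $|D|\ge am$;*
- *(b) $D$ contains a translate of $A+B$, where $\|B\|\ge am$ and $A$ is the spectrum of an instance whose size lies in $[am,m)$.*

*Then every instance of size $m$ has $|D|\ge\varepsilon m$, where $\varepsilon=\min\{a^6,1/m_0\}$.*

*Proof.* We use induction on $m$. The claim is immediate if $m<m_0$ or if (a) holds. In case (b), inequality (2) gives
$$|D|\ge(\varepsilon am)^{5/6}(am)^{1/6}=\varepsilon^{5/6}am\ge\varepsilon m. \qquad∎$$

The second tool finds parts that do not interfere with each other. A *cluster* in a partially ordered set is a subset with a distinguished element, its *pivot*, that is incomparable with all other elements of the subset. A single element is a cluster.

**Lemma 11.** *Every partially ordered set with $m$ elements contains clusters $K_1,\dots,K_r$ of total size at least $m/8$ such that, for all $i<j$, every element of $K_i$ is strictly below every element of $K_j$.*

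*Proof.* We use induction on $m$. Take a largest cluster $K$, with pivot $p$ and size $\rho$, and list all elements in a linear extension of the order.

If two elements are incomparable, then each element listed between them is incomparable with at least one of the two. Every element is incomparable with at most $\rho-1$ others. So incomparable elements are fewer than $2\rho$ positions apart.

In particular, all of $K$ is fewer than $2\rho$ positions from $p$. Hence the elements at least $4\rho$ positions before $p$ are below all of $K$, and those at least $4\rho$ positions after $p$ are above all of $K$. These two sets omit fewer than $8\rho$ elements. Apply induction to each of them and insert $K$ in between. ∎

### 3.2 Proof of Lemma 9: Rerouting in combs

Let $i,j$ be rungs with $x_i<x_j$. A path can leave $X$ by rung $i$, follow $Y$, and return by rung $j$. This changes its length by
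$$\delta(i,j)=h_i+h_j+|y_i-y_j|-(x_j-x_i).$$
For a set $S$ of rungs, let $\Delta(S)$ consist of $0$ and all values $\delta(i,j)$ with $i,j\in S$ and $x_i<x_j$. We order the rungs by writing $i\prec j$ if $x_i<x_j$ and $y_i<y_j$.

We first bound the number of signed sums.

**Lemma 12.** *The spectrum $D$ of a proper comb with $m$ rungs satisfies $\|D\|\ge m/1152$.*

*Proof.* The $x_i$ are not all equal. After reversing $X$ if necessary, there is a rung $q$ such that at least $m/2$ rungs have $x_i>x_q$. After reversing $Y$ if necessary, at least $m/4$ of these have $y_i\ge y_q$. Lemma 11, applied to these rungs, gives clusters $K_1,\dots,K_r$ of total size at least $m/32$. Put $K_0=\{q\}$.

*Claim.* For $1\le j\le r$, we have $\|\Delta(K_{j-1}\cup K_j)\|\ge|K_j|/3$.

Write $\Delta=\Delta(K_{j-1}\cup K_j)$. Fix $o\in K_{j-1}$, and let $p$ be the pivot of $K_j$. Below, $c_1,c_2,c_3$ do not depend on $i$. Every $i\in K_j$ satisfies
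$$\delta(o,i)=c_1+h_i-x_i+y_i.$$
At least a third of $K_j$ falls into one of the following classes.

1. *Rungs with $x_i=x_p$.* If there is more than one, they have equal $h_i$ and distinct $y_i$. So their values $\delta(o,i)$ are distinct.

2. *Rungs with $x_i>x_p$.* Incomparability gives $y_i\le y_p$, so $\delta(p,i)=c_2+h_i-x_i-y_i$. Up to additive constants, the difference and the sum of $\delta(o,i)$ and $\delta(p,i)$ are $2y_i$ and $2(h_i-x_i)$.

3. *Rungs with $x_i<x_p$.* Now $y_i\ge y_p$, so $\delta(i,p)=c_3+h_i+x_i+y_i$. Up to additive constants, the difference and the sum of $\delta(i,p)$ and $\delta(o,i)$ are $2x_i$ and $2(h_i+y_i)$.

In classes 2 and 3, properness implies that one of the two expressions is injective in $i$. Thus one of $\Delta$, $\Delta-\Delta$, and $\Delta+\Delta$ has at least $|K_j|/3$ elements. This proves the claim.

If $|K_1|\ge m/64$, the claim finishes the proof. Otherwise $\sum_{j\ge2}|K_j|\ge m/64$. For $j\ge2$, let $S_j=K_{j-2}\cup K_{j-1}\cup K_j$. Choosing rungs $o,p,i$ from these three clusters in order, we find
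$$\delta(o,p)+\delta(p,i)-\delta(o,i)=2h_p>0.$$
So $\Delta(S_j)\ne\{0\}$, and therefore
$$\|\Delta(S_j)\|\ge\max\{2,|K_j|/3\}\ge1+|K_j|/6.$$

Choose a residue class $J\subseteq\{2,\dots,r\}$ modulo $3$ with $\sum_{j\in J}|K_j|\ge m/192$. The sets $S_j$ with $j\in J$ span disjoint subpaths of $X$ and disjoint subpaths of $Y$. Their reroutings can therefore be performed together, and $D$ contains $w(X)+\sum_{j\in J}\Delta(S_j)$. By (1), $\|D\|\ge m/1152$. ∎

*Proof of Lemma 9.* We verify the hypothesis of Lemma 10 for proper combs, whose size is the number $m$ of rungs. Assume $m\ge40$.

Suppose first that at least $m/20$ rungs share an end. Then the comb is of type (ii).

- If the shared end is on $Y$, these rungs have distinct $x_i$. Let $q$ be the first of them along $X$. The values $\delta(q,i)$ for the others are distinct.
- If the shared end is on $X$, these rungs have distinct $y_i$. Pair each of them with one fixed rung $q$ that has a different end on $X$. The change in length is a constant plus $|y_i-y_q|$, so each value occurs at most twice.

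Either way $|D|\ge m/40$, which is alternative (a).

Otherwise, delete an edge of $X$ so that each of the two resulting subpaths carries between $0.45m$ and $0.55m$ rung ends. Do the same for $Y$. Let $m_{ij}$ count the rungs between the $i$th part of $X$ and the $j$th part of $Y$. Name the parts of $Y$ so that $m_{11}+m_{22}\ge m/2$. Since
$$|m_{11}-m_{22}|=|(m_{11}+m_{12})-(m_{12}+m_{22})|\le m/10,$$
both $m_{11}$ and $m_{22}$ are at least $m/5$.

These rungs form two vertex-disjoint combs. Both are proper, because fewer than $m/20$ rungs share any end. If $A$ and $B$ are their spectra, then $D$ contains a translate of $A+B$. Lemma 12 gives $\|B\|\ge m/5760$, so alternative (b) holds with $a=1/5760$. ∎

### 3.3 Proof of Theorem 5: Large treewidth entails combs

As in [3], Proposition 2 lets us avoid the loss incurred by grid minors.

*Proof of Theorem 5.* Let $m=\lfloor(\operatorname{tw}(G_{s,t})-1)/9\rfloor$. Since the spectrum is nonempty, we may assume $m\ge16$.

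Let $F$ be the disjoint union of a path on $3m$ vertices and a spider, consisting of a center and three legs with $m$ vertices each. Then $F$ has $6m+1$ vertices, so Proposition 2 applies to $G_{s,t}$. It yields a minor that consists of $F$ and a perfect matching between the path vertices and the leg vertices. This minor has maximum degree three, so $G_{s,t}$ contains a subdivision of it.

The two ends of the path are matched into at most two legs. The path therefore closes to a cycle that avoids a third leg. Hence $G_{s,t}$ has a subgraph $M$ made of a cycle $C$, a path $Y$ disjoint from $C$, and $m$ disjoint rungs between them. Both ends of $Y$ are ends of rungs.

A *cell* is the union of two rungs that are consecutive on $Y$ and the subpath of $Y$ between them. The cells cover all vertices of $M$ outside $C$.

By Menger's theorem in $G_{s,t}+st$, there are disjoint paths from $s$ and $t$ to $M$. They do not use the edge $st$. Let $u$ and $v$ be their ends in $M$. The union of $C$ with at most two cells contains $u$ and $v$ and is 2-connected. Within this union we extend the two paths disjointly until they first meet $C$.

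Their ends divide $C$ into two arcs, and each arc completes them to an $(s,t)$-path. Removing the chosen cells from $Y$ leaves at most three subpaths, which carry at least $m-4$ rungs. Some arc and some subpath are therefore joined by at least $(m-4)/6\ge2$ of these rungs.

Let $X$ be the $(s,t)$-path through that arc. Together with that subpath and those rungs, it forms a proper comb of type (i). Lemma 9 gives $|D(G,s,t)|\ge\gamma(m-4)/6$. ∎

### 3.4 Proof of Theorem 6: Paths with many chords

Number the vertices of $P$ in order from $s$ to $t$, and write chords as $(u,v)$ with $u<v$. A *chord system* of size $m$ is an unweighted path together with $m$ chords whose right ends are distinct. Its spectrum $D$ is the set of lengths of its paths between the two ends of the given path.

After reversing $P$ if necessary, at least half of the vertices incident with chords are right ends of chords. Keep one chord for each of them. It therefore suffices to prove $|D|=\Omega(m)$ for chord systems of size $m$. We again begin with signed sums.

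**Lemma 13.** *A chord system of size $m$ satisfies $\|D\|\ge m/2$.*

*Proof.* Scan the chords by decreasing right end. Select $(u,v)$ unless a previously selected chord $(a,b)$ satisfies $u\le a<v$. For any two selected chords, either their intervals have disjoint interiors, or one lies in the interior of the other.

Starting from $P_0=P$, apply the selected chords as shortcuts in order of nondecreasing span $b-a$. Let $P_j$ be the path after the $j$th shortcut. That shortcut replaces a subpath $F_j$ of $P_{j-1}$, of length $\lambda_j$, by one edge. Thus
$$w(P_{j-1})=w(P_j)+\lambda_j-1.$$

We assign to each chord $(u,v)$ a selected chord $(a,b)$, its *host*. A selected chord hosts itself. Any other chord is hosted by the innermost selected chord with $a<v<b$. In both cases $u\le a<v\le b$. Moreover, if the host is the $j$th shortcut, then $v$ lies on $F_j$. Let $z$ be the distance from $a$ to $v$ along $F_j$. Let $R$ be the path obtained from $P$ by replacing $P[a,b]$ with $F_j$.

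*Case $u=a$.* The first edge of $F_j$ is an edge of $P$, so $2\le z\le\lambda_j$. Using $(u,v)$ shortens $R$ by $z-1$, so $z-1\in D-D$. Put $z'=z-1$.

*Case $u<a$.* Then $v<b$, so $1\le z\le\lambda_j-1$. Let $g=a-u$. Compared with $R$:

- using $(a,b)$ changes the length by $1-\lambda_j$;
- using $(u,v)$ changes it by $1-g-z$;
- using $(u,v)$, walking back along $F_j$ to $a$, and then using $(a,b)$ changes it by $2+z-g-\lambda_j$.

The third change minus the first two is $2z$, so $2z\in2D-2D$. Put $z'=z$.

In both cases $1\le z'\le\lambda_j-1$, and $2w(P_j)+2z'$ belongs to $4D-2D$. This number lies in the interval $(2w(P_j),\,2w(P_{j-1})]$, and these intervals are disjoint for different hosts. Chords with the same host have distinct values of $z$, so at most two of them give the same $z'$. We have found at least $m/2$ elements of $4D-2D$. ∎

Next we treat the systems that cannot be cut into a left part and a right part.

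**Lemma 14.** *Suppose a chord system of size $m$ has a vertex $z$ with $u<z<v$ for all its chords $(u,v)$. Then $|D|\ge\gamma m/48$.*

*Proof.* We may assume $\gamma\le1$. Order the chords by $(u,v)\prec(u',v')$ if $u'<u$ and $v<v'$. Take clusters $K_1,\dots,K_r$ from Lemma 11. Let $[l_j,r_j]$ be the smallest interval containing the ends of the chords in $K_j$. Every chord in a later cluster has both ends outside this interval.

We shorten the path from the inside out, starting with $Q_0=P$. Let $H_j$ consist of the subpath $Q_{j-1}[l_j,r_j]$ and the edges in $K_j$, which are chords of that subpath. Obtain $Q_j$ from $Q_{j-1}$ by replacing the subpath with a shortest $(l_j,r_j)$-path of $H_j$.

Put $n_j=|D(H_j,l_j,r_j)|$. The replaced subpath visits all vertices of $H_j$, so it is a longest $(l_j,r_j)$-path there. Hence $D$ has at least $n_j$ elements in $[w(Q_j),w(Q_{j-1})]$, and
$$|D|\ge1+\sum_j(n_j-1).\tag{3}$$

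Clearly $n_j\ge2$. We claim that also $n_j\ge\gamma|K_j|/3$. Let $(a,b)$ be the pivot of $K_j$. Right ends are distinct and all chords pass over $z$, so each $(u,v)\in K_j$ satisfies one of
$$u=a,\qquad u<a<v<b,\qquad a<u<b<v.$$
Take a class with at least $|K_j|/3$ chords.

If all its chords have the same left end, they give distinct lengths when used one at a time. Otherwise it is the second or third class. Let $X$ be the path obtained from $Q_{j-1}[l_j,r_j]$ by using the shortcut $(a,b)$, and let $Y$ be the path on the skipped vertices. The chords of the class are rungs of length one between $X$ and $Y$. Their right ends are distinct, and their ends on $X$ are not all equal. So they form a proper comb of type (ii), and Lemma 9 proves the claim.

It follows that $n_j-1\ge n_j/2\ge\gamma|K_j|/6$. Now (3) gives $|D|\ge\gamma m/48$. ∎

*Proof of Theorem 6.* We verify the hypothesis of Lemma 10 for chord systems of size $m\ge2$. Let $z$ be the $\lceil m/2\rceil$th right end. The subpath from $s$ to $z$ carries a chord system of size $\lceil m/2\rceil<m$; let $A$ be its spectrum. Each of the other $\lfloor m/2\rfloor\ge m/3$ chords $(u,v)$ satisfies $u<z<v$ or $z\le u$.

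If at least $m/6$ chords are of the first kind, Lemma 14 gives $|D|\ge\gamma m/288$. This is alternative (a).

Otherwise, the subpath from $z$ to $t$ carries a chord system of size at least $m/6$. Its spectrum $B$ has $\|B\|\ge m/12$ by Lemma 13, and $D\supseteq A+B$. This is alternative (b). ∎

## 4 Win/Win reduction for Longest Detour

In this section $G$ is unweighted and $k\ge1$.

**Theorem 15.** *Longest Detour has a deterministic polynomial-time algorithm with an oracle for Long Cycle, in which every query has parameter $\ell\le120k$.*

Conversely, for $\ell\ge3$ an edge $st$ lies on a cycle of length at least $\ell$ exactly when some $(s,t)$-path has excess at least $\ell-2$. So the two problems are equivalent up to a constant factor in the parameter.

Answering the queries by Proposition 4, with repetition to reduce the error, gives the following.

**Corollary 16.** *Under the assumption of Proposition 4, Longest Detour has a bounded-error randomized algorithm with running time $2^{O(k\log\log k/(\log k)^{1/4})}n^{O(1)}$.*

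### 4.1 The algorithm

Let $H$ be a graph with terminals $s,t$. A *gate* is one of the following:

- the set of edges at $s$;
- the set of edges at $t$;
- an edge cut with exactly two edges that has $s$ and $t$ on opposite sides.

Every $(s,t)$-path uses exactly one edge of each gate. Lowering all weights in a gate by the same amount therefore only translates the spectrum.

**Lemma 17.** *Let $H$ have positive integer weights, let $s$ and $t$ be non-adjacent, and let $H+st$ be 3-connected. Suppose that every gate contains an edge of weight $1$. If $d_H(s,t)>59k$, then two $(s,t)$-paths of $H$ differ in length by at least $k$.*

The proof is in §4.2. We first use the lemma to solve Longest Detour.

---

**Algorithm R.** *Input: $(G,s,t,k)$ and an oracle for Long Cycle.*

**R1** (Initialize.) Let $G'=G_{s,t}$, with all weights equal to $1$.

**R2** (Choose a piece.) If $G'$ is the single edge $st$, accept if its weight is at least $d_G(s,t)+k$, and reject otherwise. If not, find an inclusion-minimal connected set $U\subseteq V(G')\setminus\{s,t\}$ with exactly two neighbors $p,q$. Let $H$ be $G'[U\cup\{p,q\}]$ without the edge $pq$, and take $p,q$ as its terminals.

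**R3** (Solve the piece.) If $|U|=1$, let $L$ be the length of the only $(p,q)$-path in $H$. Otherwise proceed as follows.

- **R3a** (Normalize.) For each gate of $H$ in turn, lower all its weights equally until their minimum is $1$. Let $\sigma$ be the sum of these decrements, one per gate, and let $d$ be the resulting distance from $p$ to $q$.
- **R3b** (Large distance.) If $d>59k$, accept.
- **R3c** (Small distance.) Subdivide each edge of $H$ into as many unit edges as its weight. For each $j=1,\dots,d+k$ separately, add a new $(p,q)$-path of length $j$ and ask for a cycle of length at least $2j$. If the answer for $j=d+k$ is yes, accept. Otherwise let $L=\sigma+j$ for the largest $j$ with answer yes.

**R4** (Replace the piece.) Delete $U$ from $G'$ and insert an edge $pq$ of weight $L$. If $pq$ is already present, keep the larger weight. Go to R2.

---

*Proof of Theorem 15.* We maintain three invariants.

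1. The graph $G'+st$ is 2-connected or a single edge.
2. The edges of $G'$ represent internally disjoint paths of $G$, whose lengths are the edge weights.
3. The maximum length of an $(s,t)$-path is the same in $G'$ and $G$.

Step R4 preserves all three, provided that $L$ is the maximum length of a $(p,q)$-path in $H$ before normalization.

The set $U$ exists, since every component of $G'-\{s,t\}$ has exactly two neighbors. It can be found by trying all pairs $p,q$.

If $|U|\ge2$, then $H+pq$ is 3-connected. Indeed, suppose that a set $S$ of at most two vertices separates it. Some component $U'$ of $(H+pq)-S$ avoids $p$ and $q$, and invariant 1 gives $U'$ exactly two neighbors. Minimality forces $U'=U$ and $S=\{p,q\}$. But then $S$ separates nothing. In particular, $H$ itself is 2-connected.

In R3c, the answer for $j$ is yes exactly when the normalized graph $H$ has a $(p,q)$-path of length at least $j$. Such a path forms a cycle of length at least $2j$ with the new path. Conversely, consider a cycle of length at least $2j$. If it uses the new path, its remainder is as required. Otherwise it lies in the subdivision of $H$. We then join $p$ and $q$ to it by disjoint paths and follow the longer arc. Hence $L$ is computed correctly.

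If the algorithm accepts in R3b or R3c, then two $(p,q)$-paths of $H$ differ in length by at least $k$. For R3b this is Lemma 17. Menger's theorem gives two disjoint paths from $\{s,t\}$ to $\{p,q\}$ in $G'$, and these avoid $U$. They extend both $(p,q)$-paths to $(s,t)$-paths with the same difference in length. By invariant 2, accepting is correct. The answer in R2 is correct by invariant 3.

There are at most $n$ rounds and all weights are at most $n$, so the running time is polynomial. Every query has $2j\le2(d+k)\le120k$. ∎

### 4.2 Proof of Lemma 17: Distant terminals entail long detours

Let $d=d_H(s,t)$, and assume that all $(s,t)$-paths have length in $[d,d+k)$. We show $d\le59k$. For every $(s,t)$-path $P$ and every vertex $v$ on it, the assumption implies
$$w(P[s,v])<d_H(s,v)+k.\tag{4}$$

**Rails and bridges.** Proposition 3, applied to the edge $st$ of $H+st$, gives two internally disjoint induced $(s,t)$-paths $P_1,P_2$ of $H$. We call them *rails*. Each has an inner vertex, and each $H-V(P_i)$ is connected.

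A *bridge* is either an edge off the rails with both ends on them, or a component of $H-V(P_1\cup P_2)$ together with its edges to the rails. Its vertices on the rails are its *attachments*. Because the rails are induced and non-separating, every bridge attaches to an inner vertex of each rail. Because inner rail vertices have degree at least three, each of them is an attachment.

Let $x(a)=w(P_1[s,a])$ and $y(b)=w(P_2[s,b])$. A *point* is a triple consisting of a bridge, an attachment $a$ of it inside $P_1$, and an attachment $b$ of it inside $P_2$. The point has coordinates $(x(a),y(b))$, and we put $\psi=x(a)-y(b)$.

Write $p\prec q$ if both coordinates of $p$ are smaller than those of $q$. We measure distances between points in the $\ell_1$-norm. If neither $p\prec q$ nor $q\prec p$, we call $p$ and $q$ *incomparable*; their distance is then $|\psi(p)-\psi(q)|$.

Let $p_1\prec\dots\prec p_r$ be points of distinct bridges. There are two $(s,t)$-paths $Z_1,Z_2$ that start on different rails and change rails at each $p_i$, through the same path in its bridge. Their lengths satisfy
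$$w(Z_1)+w(Z_2)\ge w(P_1)+w(P_2)+2r,$$
$$w(Z_1)-w(Z_2)=2\sum_{i=1}^r(-1)^{i+1}\psi(p_i)+(-1)^r\bigl(w(P_1)-w(P_2)\bigr).$$
All four lengths lie in $[d,d+k)$, so
$$r<k\qquad\text{and}\qquad\Bigl|\sum_{i=1}^r(-1)^i\psi(p_i)\Bigr|<k.\tag{5}$$

**Step 1: Spanned edges.** An edge of a rail is *spanned* if two incomparable points have their attachments on that rail on opposite sides of the edge. We claim that the spanned edges of each rail have total weight at most $16k$.

Repeat the following until no bridge remains. Among the points of the remaining bridges, choose incomparable points $p,q$, possibly equal, at maximum distance $\rho$. Then discard every bridge that has a point within distance $2\rho$ of $p$.

A point that survives this round is farther than $\rho$ from both $p$ and $q$. So it is comparable with both, and it is either below both or above both. Two incomparable survivors lie on the same side. The pairs chosen in different rounds are therefore linearly ordered by $\prec$, and they use different bridges.

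Go through the pairs in this order, taking alternately the point with larger and with smaller $\psi$. Apply (5) to this selection and to the opposite selection, and subtract. This gives $\sum\rho<2k$, summed over all rounds.

Now let an edge be spanned by $p',q'$, and consider the first round that discards the bridge of one of them. In that round $p'$ and $q'$ are at distance at most $\rho$. The points of a single remaining bridge form a product set. Its diameter is attained by two incomparable corners, so it is also at most $\rho$. Thus both $p'$ and $q'$ are within $4\rho$ of $p$.

Each round therefore accounts for spanned edges of total weight at most $8\rho$ on each rail. This proves the claim.

**Step 2: The two ends.** Let $sv$ be an edge of weight $1$, and let $sz$ be any other edge at $s$. Since $H-s$ is 2-connected, it has a $(z,t)$-path through $v$. Prefixing $sz$ and applying (4) at $v$ gives $w(sz)\le k$. Hence the first inner vertex $a_1$ of $P_1$ has $x(a_1)\le k$.

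We claim that if a bridge $B$ attaches to $s$, then all its inner attachments $a$ on $P_1$ have $x(a)<3k$.

If $a_1$ is an attachment of $B$, consider points of $B$ at $a_1$ and at $a$ with the same second coordinate. Both have $|\psi|<k$ by (5), so $x(a)-x(a_1)<2k$.

Otherwise, let $B'$ be a bridge attached to $a_1$. Go from $s$ through $B$ to $a$, back along $P_1$ to $a_1$, through $B'$ to an inner vertex of $P_2$, and along $P_2$ to $t$. Applying (4) at $a_1$ again gives $x(a)-x(a_1)<2k$. This proves the claim.

Symmetrically, the last edge of $P_1$ has weight at most $k$. Also, every bridge attached to $t$ has all its inner attachments on $P_1$ at positions greater than $w(P_1)-3k$.

Let $a^-$ be the last inner vertex of $P_1$ with $x(a^-)<3k$. Let $a^+$ be the first inner vertex with $x(a^+)>w(P_1)-3k$. If $x(a^+)\le x(a^-)$, then $d\le w(P_1)<6k$ and we are done. Otherwise
$$d\le6k+w(P_1[a^-,a^+]).\tag{6}$$

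**Step 3: The remaining edges.** Consider an unspanned edge $e$ between inner vertices of either rail. Every point before $e$ is below every point after $e$, and no bridge has points on both sides. Since all inner rail vertices are attachments, exactly one edge $e'$ of the other rail divides the points in the same way. This *partner* $e'$ is also unspanned, and its partner is $e$.

Let $e_1,\dots,e_r$ be the unspanned edges of $P_1[a^-,a^+]$, in order. If there are none, Step 1 and (6) finish the proof.

By Step 2, bridges attached to $s$ lie before each $e_i$, and bridges attached to $t$ lie after it. So $\{e_i,e_i'\}$ is a gate. One of its two edges has weight $1$, whence
$$w(e_i)\le1+|w(e_i)-w(e_i')|.\tag{7}$$

Choose a point $p_0$ at the first end of $e_1$. For $1\le i\le r$, choose a point $p_i$ at the second end of $e_i$. These points form a chain and belong to distinct bridges, so $r<k$ by (5).

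Divide the indices $1,\dots,r$ into four classes, according to their parity and to whether $\psi(p_i)\ge\psi(p_{i-1})$. For each class, apply (5) to the chain of all points $p_{i-1},p_i$ with $i$ in that class. Adding the four bounds gives
$$\sum_{i=1}^r|\psi(p_i)-\psi(p_{i-1})|\le4k.$$

Between $p_{i-1}$ and $p_i$, the only unspanned edge on $P_1$ is $e_i$. By the partner correspondence, the only one on $P_2$ is $e_i'$. So $\psi(p_i)-\psi(p_{i-1})$ differs from $w(e_i)-w(e_i')$ by at most the weight of the spanned edges between these two points. Step 1 now yields
$$\sum_{i=1}^r|w(e_i)-w(e_i')|\le4k+2\cdot16k=36k.$$

By (7), the edges $e_i$ have total weight at most $37k$. Together with Step 1 and (6), we obtain $d\le6k+16k+37k=59k$. ∎

## 5 Conclusion

Theorem 5 works for all weights but needs large treewidth. Theorem 6 applies to graphs of any treewidth but needs chords. A natural next question is whether connectivity can replace both: does every 3-connected graph with a cycle of length $L$ have $\Omega(L)$ distinct cycle lengths? The constant that our proof gives in Corollary 7 is very small, and we do not know its best value even for cubic Hamiltonian graphs.

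On the algorithmic side, Algorithm R stops as soon as it detects two lengths that are far apart, so it does not decide whether one prescribed length occurs. We leave open whether Exact Detour on undirected graphs can be solved in time $2^{o(k)}n^{O(1)}$.
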